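\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}

\begin{document}
\title{Lagrangian embeddings of all closed orientable three-manifolds in a Calabi-Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
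We construct a simply connected projective Calabi-Yau threefold and a K\"ahler form on it for which every closed connected orientable three-manifold is an embedded Lagrangian of Maslov class zero.
In particular, the Viterbo-Eliashberg theorem excluding hyperbolic Lagrangians from uniruled threefolds fails in Kodaira dimension zero.
The Lagrangians are built from links of affine circles in a Lagrangian torus fiber, by surgering together graphs of closed one-forms and closing them up at singular fibers.
The result is Dehn surgery on the link, and we show that these surgeries produce every closed orientable three-manifold.
\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Lagrangian Topology and Birational Geometry}
Every closed orientable three-manifold $N$ has a Lagrangian immersion in $\CC^3$, and $N\#(S^1\times S^2)$ even has a Lagrangian embedding \cite{EEMS}.
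Embedding $N$ itself is a rigid problem.
The only prime closed orientable Lagrangians in $\CC^3$ are products of a circle with a surface \cite{Fuk,Iri}.
By a theorem of Viterbo and Eliashberg \cite[Theorem 1.7.5]{EGH}, a uniruled projective threefold contains no closed hyperbolic Lagrangian, whichever K\"ahler form is chosen.

Real loci are Lagrangian, so the last result also restricts real algebraic threefolds.
This led Mangolte and Welschinger \cite{MW} to ask for the simplest real projective manifold with a hyperbolic component.
The symplectic side of that question is whether restrictions of this kind persist beyond the uniruled case.
The first class to examine is that of Calabi-Yau threefolds, whose Lagrangians of Maslov class zero are also the ones relevant to mirror symmetry.
Can a compact Calabi-Yau threefold contain a hyperbolic Lagrangian?
More generally, which three-manifolds occur?

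\subsection{Tropical Lagrangians and Flux}
Most Lagrangians in Calabi-Yau threefolds whose topology is understood fiber over a graph.
These include matching spheres \cite{ST}, the special Lagrangians over paths and loops of \cite{CL}, and the lifts of tropical curves to mirror quintics constructed in \cite{MR}.
As in the toric setting \cite{Mik}, the lifts of tropical curves are graph manifolds.
Real Lagrangians are another source, studied through their mod $2$ cohomology in \cite{AP}.
We know of no earlier example of a closed embedded hyperbolic Lagrangian in a compact K\"ahler Calabi-Yau threefold.

In \cite{Hic}, Hicks places the combinatorics in the torus \emph{fiber}.
A configuration of affine cycles in the fiber, a dimer, prescribes a bipartite pattern along which Lagrangian sections are surgered.
The flux of each surgery neck is a parameter which can be adjusted.
When the affine cycles bound Lagrangian disks coming from singular fibers, these disks close up the result to the ``dual Lagrangian'' of the fiber.
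The tropical curve underneath has a single vertex, and the topology is carried by the configuration.

We apply this method to affine circles in a three-dimensional fiber.
Such circles form a link, and the dual Lagrangian becomes a Dehn surgery on it.
The difficulty is that the link has arbitrarily many components, while the threefold has a fixed supply of singular fibers.
We use the fluxes of the necks to put all the closing pieces on different levels of local moment maps.
Separating Lagrangians by irrational fluxes is an idea of Keating, Smith and Wemyss, who used it to find infinitely many disjoint Lagrangian spheres in a symplectic six-manifold \cite[Proposition 6.11]{KSW}.

\subsection{Statement of Main Results}
Let $X$ be the crepant resolution of $T^6/(\ZZ/2)^2$ described in Section \ref{subsec:kummer}.
It is a simply connected projective threefold with trivial canonical bundle.

\begin{theorem*}[Restatement of \ref{thm:main}]
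There is a K\"ahler form $\omega$ on $X$ such that every closed connected orientable three-manifold is diffeomorphic to an embedded Lagrangian submanifold of $(X,\omega)$ with vanishing Maslov class.
\end{theorem*}

A Lagrangian with vanishing Maslov class is orientable.
The theorem therefore determines exactly which closed connected manifolds occur as Maslov zero Lagrangians in compact Calabi-Yau threefolds, and a single symplectic manifold contains them all.
The class of $\omega$ is irrational.
If the form may depend on the three-manifold, it can be taken to be a polarization.

\begin{corollary*}[Restatement of \ref{cor:integral}]
Every closed connected orientable three-manifold embeds in $X$ as a Maslov zero Lagrangian for some Ricci-flat K\"ahler form with integral class.
\end{corollary*}

Projective threefolds of negative Kodaira dimension are uniruled.
So zero is the least Kodaira dimension of a projective threefold containing a closed hyperbolic Lagrangian.
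We do not claim that our Lagrangians are real loci or special Lagrangians.

The topological input may be of separate interest.
Following \cite{HP}, we call a straight circle in the three-torus a rod.

\begin{theorem*}[Restatement of \ref{thm:rods}]
Every closed connected orientable three-manifold is obtained from the three-torus by surgery, with the flat framing, on a link of rods parallel to the coordinate axes.
\end{theorem*}

\subsection{Outline of Construction}
Section \ref{sec:background} describes a surgery neck with prescribed flux, and the threefold $X$.
The exceptional curves of $X$ have areas $s$ and $\sqrt2 s$.
These generate a dense subgroup $\Gamma\subset\RR$.

Section \ref{sec:links} proves the theorem on rods.
Surgery on rods in two of the directions turns the three-torus into $S^2\times S^1$, and turns the rods in the third direction into a framed pure braid.
All pure braids with even framings arise in this way.

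Section \ref{sec:disks} takes place in a Kummer surface $K$.
We show that a Lagrangian section extends over a singular fiber whenever its flux lies in a certain coset of $\Gamma$.
This gives a large supply of punctured Lagrangian spheres (\emph{sheets}) and Lagrangian disks (\emph{caps}) in $K$.

Section \ref{sec:main} assembles the Lagrangian.
The threefold contains three copies of $(\text{annulus})\times K$ which cross near a torus fiber.
To each rod in this fiber we attach a solid torus, made from two sheets, two caps and part of a second fiber.
Pieces in the same copy are separated by their position in the annulus.
Pieces in different copies are separated by their position in the torus fibers.

\section{Some Background}
\label{sec:background}
We write $\TT=\RR/\ZZ$.
The letters $(i,j,k)$ always denote a cyclic permutation of $(1,2,3)$.

\subsection{Graphs and Lagrangian Surgery}
\label{subsec:surgery}
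Use the symplectic form $\sum dx_l\wedge dy_l$, and identify a one-form with its vector of coefficients.
A closed one-form $\alpha$ in the variables $x$ has a Lagrangian graph $\{y=y^0+\alpha(x)\}$.
So does a closed one-form $\xi$ in the variables $y$, namely $\{x=x^0+\xi(y)\}$.
We produce such forms by the following observation.

\begin{claim}
\label{claim:extension}
Let $Y$ be a compact manifold with boundary, $U\subset Y$ an open set and $Z\subset U$ a compact set.
Consider a finite dimensional vector space of pairs $(\xi,\beta)$, where $\xi\in H^1(Y;\RR)$ and $\beta$ is a closed form on $U$ representing $\xi|_U$.
One can assign to each pair a representative of $\xi$ which equals $\beta$ near $Z$, and which depends linearly on the pair.
\end{claim}
\begin{proof}
It suffices to treat a basis.
Take any representative $\alpha$ and write $\alpha-\beta=dg$ on $U$.
Then use $\alpha-d(\chi g)$, where $\chi$ is supported in $U$ and equals $1$ near $Z$.
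\end{proof}

By linearity, small data give $C^\infty$-small forms.
On a planar surface, the claim extends any closed form given near the boundary whose boundary periods sum to zero.

Near a point $q$ of a flat surface we write $\vartheta=\frac1{2\pi}d\arg(\,\cdot-q)$.
Near a cone point modelled on $\RR^2/\pm1$ we write $\vartheta=\frac1\pi d\arg$.
In both cases $\vartheta$ has period one around the point.
We need the Polterovich handle \cite{Pol} with a prescribed period around its waist.

\begin{lemma}
\label{lemma:neck}
Fix $\delta>0$.
For all sufficiently small $m\in\RR$ there is an embedded Lagrangian annulus
\[Z_m\subset\{(x,y)\in\RR^2\times\RR^2\;:\;|x|\le\delta,\ |y|\le\delta\}\]
with the following properties.
\begin{itemize}
\item It meets $\{|x|=\delta\}$ exactly in one boundary circle, near which it is the graph $y=m\vartheta(x)$.
\item It meets $\{|y|=\delta\}$ exactly in the other boundary circle, near which it is the graph $x=-m\vartheta(y)$.
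\end{itemize}
\end{lemma}
\begin{proof}
Choose an embedded arc $(\gamma_1,\gamma_2)$ in $[0,\delta]^2\setminus\{0\}$ from $(\delta,0)$ to $(0,\delta)$ which follows the axes outside $[0,\delta/2]^2$.
Let $R_\phi$ be rotation by $\phi$, and let $Z_m$ consist of the points
\[x=R_\phi(\gamma_1,-\nu\gamma_2),\qquad y=R_\phi(\gamma_2,\nu\gamma_1),\qquad\text{where }\nu=\frac{m}{2\pi(\gamma_1^2+\gamma_2^2)}.\]
This surface is invariant under the diagonal rotation, and lies in the level set $\det(x,y)=m/2\pi$ of its moment map.
It is therefore Lagrangian.
It is embedded for $m=0$, and so for small $m$.
Setting $\gamma_2=0$ or $\gamma_1=0$ gives the two graphs.
For small $m$, the portion with $\gamma_1,\gamma_2\le\delta/2$ has $|x|,|y|<\delta$.
\end{proof}

In dimension six we use $\TT\times Z_m$, which we call a \emph{neck of flux $m$}.
For $m=0$ it is the usual surgery along a clean intersection in a circle \cite{MWu}.

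\subsection{A Kummer Threefold}
\label{subsec:kummer}
Let $E_i=\CC/\ZZ[\sqrt{-1}]$, with coordinate $z_i=x_i+\sqrt{-1}y_i$.
Give $A=E_1\times E_2\times E_3$ the form $\sum dx_i\wedge dy_i$.
Let $g_i$ be the involution which fixes $z_i$ and negates $z_j,z_k$, and let $G=\{1,g_1,g_2,g_3\}$.
The fixed curves of $g_i$ are $E_i\times\{p\}$, for the sixteen two-torsion points $p\in E_j\times E_k$.
The crepant resolutions of $A/G$ are well known \cite{VW}.
We need a K\"ahler form on one of them which is locally a product.

Put $c(p)=1$ if an even number of the four real coordinates of $p$ equal $\frac12$, and $c(p)=\sqrt2$ otherwise.
For small $s>0$, remove from $A/G$ the neighborhoods
\[\{\pi|(z_j,z_k)-p|^2<s\,c(p)\}\]
of the singular curves.
Then take the symplectic cut \cite{Ler} with respect to the diagonal rotations of $(z_j,z_k)-p$.
Call the result $(X,\omega)$.
The complement of its exceptional divisors is symplectically an open subset of $A/G$, and we keep using the flat coordinates there.

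\begin{prop}
\label{prop:kahler}
For small $s$, the space $X$ is smooth, and $\omega$ is K\"ahler for a complex structure in which $X$ is a crepant resolution of $A/G$.
The complex structure and holomorphic volume form are those of $A/G$ outside a neighborhood of radius $O(\sqrt s)$ of the singular curves.
The threefold $X$ is simply connected and projective, and $h^{2,0}(X)=0$.
\end{prop}
\begin{proof}
The singular curves meet in threes at the two-torsion points of $A$.
Center the coordinates at such a point and work on the polydisk $\{|z_i|<\frac18\}$.
Let $c_1,c_2,c_3$ be the weights of the three curves, and put
\[\mu_i=\tfrac12|z_i|^2,\qquad \ell_i=\tfrac12\left(\mu_j+\mu_k-\tfrac{sc_i}{2\pi}\right).\]
The cut of $\CC^3/G$ is toric, with polyhedron $\{\mu_i\ge0,\ \ell_i\ge0\}$.
Its lattice is generated by the facet normals $e_i$ and $n_i=\frac12(e_j+e_k)$.
The $c_i$ satisfy the strict triangle inequalities.
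So there are four vertices, one with normals $\{n_1,n_2,n_3\}$ and three with normals $\{e_i,n_j,n_k\}$.
Each triple is a lattice basis, so the cut is smooth.

We use the description of toric K\"ahler structures by symplectic potentials \cite{Gui,ACGT}.
Let $l$ run over the normalized defining functions of the facets.
Suppose that $u-\frac12\sum l\log l$ is smooth up to the boundary, and that $u$ has positive Hessian on the interior of every face.
Then $u$ defines a compatible integrable complex structure.
Its holomorphic toric coordinates have the given angles, and moduli proportional to $\exp(\partial u/\partial\mu_i)$.

Let $\chi\ge0$ equal $1$ near $0$ and vanish on $[s,\infty)$.
Define $\psi$ by $\psi''(\ell)=\chi(\ell)/\ell$ and $\psi|_{[s,\infty)}=0$.
Then $\psi$ is convex, and $\psi-\ell\log\ell$ is smooth at $0$.
Hence
\[u=\tfrac12\sum\mu_i\log\mu_i+\tfrac12\sum\psi(\ell_i)\]
satisfies the conditions.
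Its holomorphic coordinates are
\[w_i=z_i\exp\tfrac14\big(\psi'(\ell_j)+\psi'(\ell_k)\big).\]
For small $s$ we have $w_i=z_i$ wherever $|z_i|\ge\frac1{16}$.
So these coordinates identify the cut of the polydisk with its toric resolution.
All facet normals have coordinate sum one, so $dw_1\wedge dw_2\wedge dw_3$ extends without zeros.

Where $|z_i|\ge\frac1{16}$, the terms $\psi(\ell_j)$ and $\psi(\ell_k)$ vanish.
There the K\"ahler structure is the product of the flat one in $z_i$ with a toric one in $(z_j,z_k)$.
Use this product along the rest of the $i$-th singular curve, and the flat structure away from the singular curves.
The structures and the maps $z\mapsto w$ agree on overlaps.
This proves the first two assertions.

There is no $G$-invariant holomorphic two-form on $A$.
So $h^{2,0}(X)=0$, and the K\"ahler manifold $X$ is projective.
The group of affine maps of $\CC^3$ covering $G$ is generated by elements with fixed points, so $A/G$ is simply connected.
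Resolving quotient singularities does not change the fundamental group \cite[Theorem 7.8]{Kol}.
\end{proof}

The same cuts applied to $(E_j\times E_k)/\pm1$ give a symplectic Kummer surface $K$, which does not depend on $i$.
Throughout the paper we put
\[\Gamma=s\ZZ+\sqrt2s\ZZ.\]

\section{Three-Manifolds from Affine Links}
\label{sec:links}
This section is purely topological.
Let $y_1,y_2,y_3$ be the coordinates of $\TT^3$.

\begin{definition}
A \emph{rod of type $i$} is a circle $r=\{y_j=t',\ y_k=t''\}\subset\TT^3$, oriented by $y_i$.
A \emph{rod link} $R$ is a finite collection of disjoint rods.
The \emph{flat longitude} $\lambda_r$ is a nearby translate of $r$.
We write $\TT^3_R$ for the result of the Dehn surgery on $R$ in which every $\lambda_r$ bounds a disk.

The link is \emph{separated} if distinct rods of the same type have distinct flat longitudes in $H_1(\TT^3\setminus R;\QQ)$.
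\end{definition}

\subsection{Even Pure Braids}
\begin{lemma}
\label{lemma:pure}
Every closed connected orientable three-manifold is obtained from $S^3$ by surgery with even framings on the closure of a pure braid.
\end{lemma}
\begin{proof}
Every such manifold is surgery on a link with even framings \cite{Kap}.
By Alexander's theorem the link is the closure $\hat\beta$ of a braid $\beta$ on $n$ strands.
We induct on the number of strands minus the number of components, using the Kirby moves of \cite[Chapter 5]{GS}.

Suppose that $\beta$ is not pure.
After conjugation, the positions $n-1$ and $n$ belong to the same component.
Write $\beta=\beta'\sigma_{n-1}$.
In $\hat\beta'$ these positions belong to distinct components $J_1$ and $J_2$, and $\hat\beta$ is obtained by joining them with a half-twisted band.
Take a thin disk which crosses this band orthogonally along its core and meets each of $J_1,J_2$ once.
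Let $J_3$ be its boundary.

Give $J_2$ and $J_3$ framing zero, and give $J_1$ framing $f$.
Slide $J_1$ over $J_2$ along the band.
Now the disk meets the link only in $J_2$, so $J_3$ is a zero-framed meridian of $J_2$ and the two cancel.
What remains is $\hat\beta$, with framing $f+2\operatorname{lk}(J_1,J_2)$ on the joined component.
Thus for a suitable even $f$, surgery on $\hat\beta'\cup J_3$ gives the original manifold.

Seen along the direction of the braid, $J_3$ is a figure eight with one crossing, and with one lobe around each of the strands $n-1$ and $n$.
Put the outer tip of the second lobe at position $n+1$.
Traverse $J_3$ from this tip, in the direction which reaches the lower branch of the crossing first.
We can isotope $J_3$ so that it rises monotonically along this route and then descends by a straight segment at position $n+1$.
A trivial closed strand at this outermost position bounds a disk which misses the rest of the link.
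Across that disk, the descending segment is isotopic to the closing arc of an $(n+1)$-st strand.

So $\hat\beta'\cup J_3$ is a closed braid with one more strand and two more components than $\hat\beta$.
This completes the induction.
\end{proof}

We rephrase the lemma using mapping classes.
Let $S$ be a sphere with holes labelled $0,\dots,n$, and regard hole $0$ as the outer boundary of a disk.
The mapping class group of $S$, fixing the boundary pointwise, is the group of framed pure braids on $n$ strands.
Surgery on the closure of a framed pure braid $\phi$ is the open book with monodromy $\phi$.
This is the mapping torus of $\phi$, with each boundary torus filled so that a circle $\{pt\}\times\TT$ bounds a disk.

Arrange the holes $1,\dots,n$ on a line.
For $a<b$, join holes $a$ and $b$ by an arc $\gamma_{ab}$, with all arcs on the same side of the line.
Let $\tau_{ab}$ be the Dehn twist around $\gamma_{ab}$ and its two holes, and $\tau_a$ the twist around hole $a$.
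The elements $\tau_{ab}\tau_a^{-1}\tau_b^{-1}$ are Artin's generators with zero framings.
So the pure braids with even framings are generated by
\begin{equation}
\tau_{ab}\tau_a^{-1}\tau_b^{-1}\quad(1\le a<b\le n),\qquad\tau_a^2\quad(1\le a\le n).
\label{eq:generators}
\end{equation}

\subsection{Braids from Rods}
Let $F$ be the $(y_1,y_2)$-torus with small holes around the points $p_a=\frac{a+1}{n+2}(1,1)$, for $0\le a\le n$.
A \emph{row} is a circle $\{y_2=\text{const}\}$ in $F$, and a \emph{column} is a circle $\{y_1=\text{const}\}$ in $F$.
For a row or column $l$, let $F_l$ be obtained by cutting $F$ along $l$ and gluing in two disks.
It is a sphere with $n+1$ holes.

Suppose that one of $l,l'$ is a row and the other is a column.
A regular neighborhood $H$ of $l\cup l'$ is a one-holed torus, which becomes a disk in both $F_l$ and $F_{l'}$.
So there is a diffeomorphism
\[\phi_{l,l'}:F_l\to F_{l'}\]
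which is the identity outside $H$.
It is unique up to isotopy, and $\phi_{l',l}=\phi_{l,l'}^{-1}$.

\begin{definition}
A \emph{word} is a sequence $w=(l_0,\dots,l_M)$ of alternating rows and columns with $l_M=l_0$ and $M\geq 2$.
Its \emph{monodromy} is the mapping class $\phi(w)=\phi_{l_{M-1},l_M}\circ\dots\circ\phi_{l_0,l_1}$ of $F_{l_0}$.
Its rod link $R(w)$ consists of the rods $\{p_a\}\times\TT$ and the rods $l_\nu\times\{\nu/M\}$ for $0\le\nu<M$.
\end{definition}

\begin{claim}
\label{claim:openbook}
The manifold $\TT^3_{R(w)}$ is the open book with monodromy $\phi(w)$.
\end{claim}
\begin{proof}
First do the surgeries on the rods $l_\nu\times\{\nu/M\}$ inside $F\times\TT$.
The surface $F\times\{\nu/M\}$ meets the boundary of a neighborhood of such a rod in two flat longitudes.
These bound disks after surgery, and the disks cut the new solid torus into two $2$-handles.
The surgered manifold is therefore a cyclic union of cobordisms from $F_{l_\nu}$ to $F_{l_{\nu+1}}$.
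Each is $F\times[0,1]$ with $2$-handles attached along $l_\nu\times\{0\}$ and $l_{\nu+1}\times\{1\}$.

These handles cancel the two $1$-handles of $H\times[0,1]$, leaving a ball.
So the product structure outside $H$ extends over the cobordism, and it induces $\phi_{l_\nu,l_{\nu+1}}$.
We obtain the mapping torus of $\phi(w)$.
The flat longitudes of the remaining rods are its circles $\{pt\}\times\TT$.
\end{proof}

Let $\su_0=\{y_2=0\}$, and take $S=F_{\su_0}$.
For $\gamma_{ab}$ we take the arc which leaves hole $a$ in the direction of increasing $y_2$, and then turns in the direction of increasing $y_1$ to reach hole $b$.
These arcs lie above the diagonal in a square which contains the holes $1,\dots,n$ and misses hole $0$.
So they can be used in \eqref{eq:generators}.

For $1\le a\le b\le n$, let $\sv$ and $\sv'$ be columns just left and just right of hole $a$.
Let $\su$ and $\su'$ be rows just above and just below hole $b$.
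Define
\[w_{ab}=(\su_0,\sv,\su,\sv',\su',\sv,\su_0).\]

\begin{lemma}
\label{lemma:square}
We have $\phi(w_{ab})=(\tau_{ab}\tau_a^{-1}\tau_b^{-1})^{\pm1}$ for $a<b$, and $\phi(w_{aa})=\tau_a^{\pm2}$.
\end{lemma}
\begin{proof}
Let $\phi'$ be the monodromy of $(\sv,\su,\sv',\su',\sv)$.
Let $H\subset F$ be a neighborhood of the union of the two thin annuli between $\sv,\sv'$ and between $\su,\su'$.
It contains only the holes $a$ and $b$.
Its image $H_\sv\subset F_\sv$ is a disk with these holes, and $\phi'$ is supported there.

For $a<b$ the arc $\gamma_{ab}$ lies in $H$ and misses $\sv$.
So $H_\sv$ is a regular neighborhood of this arc and its two holes.
The arc also misses $\su_0$, so $\phi_{\sv,\su_0}$ is the identity near it.
For $a=b$ the surface $H_\sv$ is a collar of hole $a$.
In both cases it remains to identify $\phi'|_{H_\sv}$.

A framed pure braid on at most two strands is determined by its linking matrix $(\ell_{ef})$.
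Let $\mu_e$ and $\lambda_e$ be the meridian and flat longitude at hole $e$, and let $\lambda_\partial$ be a circle $\{pt\}\times\TT$ over the outer boundary of $H$.
The first homology of the mapping torus is free on $\lambda_\partial$ and the $\mu_e$.
Up to an overall sign, the linking matrix is given by $\lambda_e-\lambda_\partial=\sum_f\ell_{ef}\mu_f$.

By the proof of Claim \ref{claim:openbook}, this mapping torus is $H\times\TT$ surgered along the rods $\sv,\su,\sv',\su'$, listed by increasing $y_3$.
Orient all meridians by the right-hand rule.
The class of a straight circle of type $i$ changes
\begin{itemize}
\item by $+\mu_r$ when it is translated across a rod $r$ of type $j$ in the direction of increasing $y_k$;
\item by $-\mu_r$ when it is translated across a rod $r$ of type $k$ in the direction of increasing $y_j$.
\end{itemize}
Translate the flat longitude of $\sv$ to that of $\sv'$, crossing the rod at hole $a$ and the rod $\su$.
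Both longitudes vanish after surgery, so $\mu_a-\mu_\su=0$.
Translating the flat longitude of $\su$ to that of $\su'$ gives $\mu_b+\mu_{\sv'}=0$ in the same way.

Now translate $\lambda_\partial$ to the holes.
If $a<b$, we reach hole $a$ by crossing $\sv'$ from the right, and hole $b$ by crossing $\su$ from above.
Hence
\[\lambda_a-\lambda_\partial=\mu_{\sv'}=-\mu_b,\qquad\lambda_b-\lambda_\partial=-\mu_\su=-\mu_a.\]
So the linking number is $\pm1$ and both framings are zero.
If $a=b$ we cross both rods, and $\lambda_a-\lambda_\partial=-2\mu_a$.
\end{proof}

\begin{example}
For $n=0$, the word $(\su_0,\sv,\su_0)$ gives three rods, one of each type, and the surgery is $S^3$.
This reverses the description of $\TT^3$ as zero surgery on the Borromean rings.
For $n=1$, the word $w_{11}$ gives eight rods, and the surgery is $\mathbb{RP}^3$.
\end{example}

\begin{theorem}
\label{thm:rods}
Every closed connected orientable three-manifold is diffeomorphic to $\TT^3_R$ for a separated rod link $R$.
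The coordinates $t',t''$ of all the rods may be taken to be distinct numbers in $(\frac18,\frac14)$.
\end{theorem}
\begin{proof}
Monodromies compose when words are concatenated at $\su_0$, and reversing a word inverts its monodromy.
By Lemmas \ref{lemma:pure} and \ref{lemma:square} and Claim \ref{claim:openbook}, the manifold is $\TT^3_{R(w)}$ for some word $w$.
Append words $(\su_0,\sv,\su_0)$ to $w$, with one column $\sv$ in each of the $n+1$ gaps between the holes.
This does not change the monodromy.

Let $r\ne r'$ be rods of the same type.
There are rods $q,q'$ of a second type which separate $r$ from $r'$ in the circle coordinate that is constant on all four.
For types $1$ and $2$ this is because $w$ alternates, and for type $3$ it is because of the appended columns.
A straight annulus from $q$ to $q'$ then meets $\lambda_r$ once and misses $\lambda_{r'}$.
Intersection with this annulus is a class in $H^1(\TT^3\setminus R;\ZZ)$, so the link is separated.

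Small translations of the rods make their coordinates distinct.
A product of three circle diffeomorphisms moves the coordinates into $(\frac18,\frac14)$.
Both operations preserve flat longitudes.
\end{proof}

\section{Lagrangians in the Kummer Surface}
\label{sec:disks}
Write the coordinates of $K$ as $(z',z'')$, with $x=(x',x'')$ and $y=(y',y'')$.
Away from the exceptional spheres, each of $x$ and $y$ maps $K$ to the pillowcase $\TT^2/\pm1$ with Lagrangian fibers.
The part of $K$ where $x$ lies in a closed disk around a cone point will be called an \emph{$x$-box}, and we define \emph{$y$-boxes} likewise.
A region defined by such inequalities is understood to include the exceptional spheres at the orbifold points inside it.
Each box contains four exceptional spheres, and both weights $1$ and $\sqrt2$ occur among them.

\subsection{Extending Sections over a Singular Fiber}
Assign weights $c_p\in\{1,\sqrt2\}$ to the four two-torsion points $p\in\TT^2$, using both values.
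Let $M_s$ be the symplectic cut of $(\RR^2_x\times\TT^2_y)/\pm1$ with an exceptional sphere of area $sc_p$ at each point $(0,p)$.
An $x$-box of radius $\rho$ is the region $\{|x|\le\rho\}$ of such an $M_s$.
So is a $y$-box, after the unitary change of coordinates $(x,y)\mapsto(y,-x)$.

\begin{prop}
\label{prop:box}
Fix $0<\rho<\frac18$ and a two-torsion point $e\in\TT^2$.
For all sufficiently small $s>0$ there is a number $f_0=O(s)$ with the following properties.
\begin{itemize}
\item For every $f\in f_0+\Gamma$ there is an embedded Lagrangian disk $D_f\subset\{|x|\le\rho\}\subset M_s$ whose part over $\rho/2\le|x|\le\rho$ is the graph $y=e+f\vartheta(x)$.
\item The disk $D_{f_0}$ lies in $\{|y-e|<\frac18\}$.
\end{itemize}
\end{prop}

It is essential that one value of $s$ works for all $f$.
We obtain this by constructing symplectomorphisms of $M_s$ which change the flux, and iterating them.
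Symplectomorphisms which act as irrational translations away from the singular fibers of an almost toric fibration also appear in \cite{Sch}.
Ours come from Dehn twists, through a deformation of $T^*S^2$ of the kind used in \cite{Sei}.

We first smooth the orbifold points.
The group $SO(3)\times\RR_{>0}$ acts freely and transitively on $(\CC^2\setminus0)/\pm1$ and on $T^*S^2\setminus S^2$.
Here $SO(3)=SU(2)/\pm1$, and $\RR_{>0}$ acts by the Liouville flow.
The moment map of $(1,0)\in\CC^2$ vanishes on the real rotations.
So there is a covector with the same moment map, based at a point fixed by the real rotations.
The equivariant map taking $(1,0)$ to this covector preserves moment maps, and hence Liouville forms.
It takes $\RR^2$ to a cotangent fiber.
The same holds for $\sqrt{-1}\RR^2$, which is an $SU(2)$-translate of $\RR^2$.

Using this map, replace each orbifold point $(0,p)$ by a Lagrangian sphere $V_p$.
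Call the result $(M,\omega_M)$.
Let $W_p\supset V_p$ be the region corresponding to the closed ball of radius $\rho/8$.
The closure of $\{y=e\}$ is a Lagrangian plane $D$.
The closure of $\{x=0\}$ is a Lagrangian sphere $P$, which meets each $V_p$ transversely in one point.
Orient the spheres so that $P\cdot V_p=1$.

Let $\eta_p$ be a closed $SO(3)$-invariant two-form supported in the interior of $W_p$, with $\int_{V_p}\eta_p=1$.
Put $\eta=\sum c_p\eta_p$.

\begin{claim}
\label{claim:comparison}
For small $s>0$ there is a symplectomorphism $(M,\omega_M+s\eta)\to M_s$ which is the identity outside the $W_p$.
\end{claim}
\begin{proof}
Let $W$ be either $(W_p,\omega_M+s\eta)$ or the corresponding region of $M_s$.
It is a Hamiltonian $SO(3)$-manifold.
All of its orbits are free, except for one symplectic sphere of area $sc_p$.
No orbit is isotropic, so the moment map $\mu$ has no zeros.

Let $Y$ be the preimage under $\mu$ of an open ray.
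By the symplectic cross-section theorem \cite[Theorem 26.7]{GuS}, $Y$ is a symplectic surface and $W=SO(3)\times_{SO(2)}Y$.
The form on $W$ is determined by the form on $Y$ and the moment map $|\mu|$ of the circle action.
The quotient $Y/SO(2)$ is an interval, and the action is free apart from one fixed point.
So $Y$ is a disk.

The value of $|\mu|$ at the fixed point is determined by the area $sc_p$.
Near their boundaries the two versions of $Y$ coincide, together with their moment maps.
Action-angle coordinates therefore identify both with the same round disk.
In these coordinates, the given identification near the boundary is a rotation through an angle depending on the radius.
Cutting off this angle extends it to an equivariant symplectomorphism of the disks.
This induces the required map.
\end{proof}

Let $M'=\{|x|<\rho/2\}\subset M$.
Let $\tilde\vartheta$ be $\vartheta(x)$ multiplied by a function of $|x|$ which vanishes for $|x|\le\rho/8$ and equals $1$ for $|x|\ge\rho/4$.
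Then $d\tilde\vartheta$ has compact support in $M'$.
It is Poincar\'e dual, up to sign, to the class $\Phi$ of a torus $\{x=\text{const}\}$.
The \emph{shear by $f$} is the map $(x,y)\mapsto(x,y+f\vartheta(x))$ of $M\setminus M'$.

\begin{claim}
\label{claim:moser}
Let $\eta',\eta''$ be closed two-forms with compact support in $M'$, and suppose that $[\eta'']-[\eta']=\kappa[d\tilde\vartheta]$ in $H^2_c(M';\RR)$.
For small $s$ there is a symplectomorphism $(M,\omega_M+s\eta')\to(M,\omega_M+s\eta'')$ which is the shear by $s\kappa$ outside $M'$.
It converges uniformly to the identity as $s\to0$.
\end{claim}
\begin{proof}
Write $\eta''-\eta'=d\beta$, where $\beta-\kappa\tilde\vartheta$ has compact support in $M'$.
For small $s$, the forms $\omega^u=\omega_M+s\eta'+us\,d\beta$ are symplectic for all $u\in[0,1]$.
Moser's vector field $v_u$, defined by $\iota_{v_u}\omega^u=-s\beta$, has size $O(s)$.
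Outside $M'$ it equals $s\kappa\,\vartheta(x)\cdot\partial_y$.
So its flow is complete, and the time-one map has the stated properties.
\end{proof}

\begin{claim}
\label{claim:shears}
For small $s$, the shear by every element of $\Gamma$ extends to a symplectomorphism of $(M,\omega_M+s\eta)$.
\end{claim}
\begin{proof}
After collapsing the $V_p$, the space $M'$ retracts to $P$, and a torus fiber covers $P$ twice.
Also $\Phi\cdot V_p=0$ and $V_p\cdot V_p=-2$.
So, with the appropriate orientation, $\Phi=2P+\sum V_p$ in $H_2(M')$.

The Dehn twist in a Lagrangian sphere $V\subset M'$ is a symplectomorphism of $(M,\omega_M)$ with compact support in $M'$.
It acts on homology by $v\mapsto v+(v\cdot V)V$.
Fix $p$.
Apply to $P$ the twists in the three spheres $V_q$ with $q\ne p$, and then the twist in $P$.
The result is a Lagrangian sphere $V_p'$ in the class $\Phi-V_p$.

Let $\theta_p$ be the twist in $V'_p$ followed by the twist in $V_p$.
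It fixes the classes $V_q$ for $q\ne p$, and it sends
\[V_p\mapsto2\Phi-V_p\mapsto2\Phi+V_p.\]
The class $[\eta]\in H^2_c(M';\RR)$ is Poincar\'e dual to $-\frac12\sum c_qV_q$.
Therefore $[\theta_p^*\eta]-[\eta]=\pm c_p[d\tilde\vartheta]$.
Now compose
\[(M,\omega_M+s\eta)\longrightarrow(M,\omega_M+s\theta_p^*\eta)\xrightarrow{\ \theta_p\ }(M,\omega_M+s\eta),\]
where the first map is given by Claim \ref{claim:moser}.
Outside $M'$ this is the shear by $\pm sc_p$.
For small $s$ all four of these maps exist.
The numbers $sc_p$ generate $\Gamma$, so their compositions and inverses give all the required shears.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
Orient $D$ so that $\int_Dd\tilde\vartheta=1$, and put $\kappa=\int_D\eta$.
The restriction of $\eta-\kappa\,d\tilde\vartheta$ to the open disk $D\cap M'$ has compact support and integral zero.
So it has a primitive with compact support.
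Extend this primitive to a one-form $\beta$ with compact support in $M'$, and put $\eta'=\eta-\kappa\,d\tilde\vartheta-d\beta$.
Then $D$ is Lagrangian for $\omega_M+s\eta'$.

Move $D\cap\{|x|\le\rho\}$ to $M_s$ by Claims \ref{claim:moser} and \ref{claim:comparison}.
Its image is the disk $D_{f_0}$, with $f_0=s\kappa$.
It lies in $\{|y-e|<\frac18\}$ for small $s$, since the first map is close to the identity and the second is supported in the $W_p$.
The other disks are its images under the maps of Claim \ref{claim:shears}.
\end{proof}

\subsection{Caps and Sheets}
\label{subsec:pieces}
Let $\mathcal B\subset K$ be the $y$-box of radius $\frac1{20}$ around $y=(0,\frac12)$.

\begin{lemma}[Caps]
\label{lemma:caps}
There is a number $0<h<\frac1{100}$ such that, for all sufficiently small $s$, there are cosets $\Gamma^-,\Gamma^+$ of $\Gamma$ in $\RR$ with the following properties.
\begin{itemize}
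\item For $a\in\Gamma^-$ with $|a|<h/4$ there is an embedded Lagrangian disk
\[C^-(a)\subset\{|y'|\le\tfrac18\}\cap\big(\mathcal B\cup\{|x'-\tfrac12|<\tfrac18\}\big).\]
It meets $\{y'=\frac18\}$ in its boundary, near which it is given by $x=(\frac12,h+a)$.
\item For $b\in\Gamma^+$ with $|b|<h/4$ there is an embedded Lagrangian disk
\[C^+(b)\subset\{|y''-\tfrac12|\le\tfrac18\}\cap\big(\mathcal B\cup\{|x''-\tfrac12|<\tfrac18\}\big).\]
It meets $\{y''=\frac38\}$ in its boundary, near which it is given by $x=(h+b,\frac12)$.
\end{itemize}
\end{lemma}
\begin{proof}
The region $\{|y'|\le\frac18\}$ of the $y$-pillowcase is a disk with cone points $(0,0)$ and $(0,\frac12)$.
Remove disks of radius $\frac1{20}$ around them to get a pair of pants.
Let $f_0$ be the small flux given by Proposition \ref{prop:box} for the box at $(0,0)$ and the section $x=(\frac12,0)$.

By Claim \ref{claim:extension} there is a closed form $\zeta$ on the pair of pants which equals
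\[(h+a)\,dy''\text{ near }y'=\tfrac18,\qquad f_0\vartheta\text{ near the first hole},\qquad(h+a-f_0)\vartheta\text{ near the second}.\]
It satisfies $|\zeta|\le C(|h+a|+|f_0|)$ for an absolute constant $C$.
Choose $h$ with $2Ch<\frac18$, and take $s$ so small that $|f_0|<h/2$.
Then the graph $x=(\frac12,0)+\zeta(y)$ lies in $\{|x'-\frac12|<\frac18\}$.
So does the disk $D_{f_0}$ which closes it up in the first box.

The second box is $\mathcal B$.
By Proposition \ref{prop:box}, the graph closes up there whenever $a$ lies in a certain coset $\Gamma^-$.
The disk $C^+(b)$ is constructed in the same way over $\{|y''-\frac12|\le\frac18\}$, whose cone points are $(\frac12,\frac12)$ and $(0,\frac12)$.
\end{proof}

We now fix $h$.
From here on, $x$-boxes have radius $h/4$.
We also fix $s$, small enough that Lemma \ref{lemma:caps} holds, that Proposition \ref{prop:box} applies to the four $x$-boxes with $e=0$, and that the neighborhood in Proposition \ref{prop:kahler} has radius less than $h/100$.
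\emph{This fixes $(X,\omega)$ for the rest of the paper.}

Sheets are sections of the other fibration.
Choose an odd function $\chi:\TT\to\RR$ which equals $1$ on $[\frac h2,\frac{3h}2]$ and vanishes on $[\frac14,\frac34]$.
For a pair $t=(t',t'')$ of real numbers, which we call a \emph{phase}, put
\begin{equation}
\alpha_t=\begin{cases}
t''dx''+t'\,d\big(\chi(x'')(x'-h)\big)&\text{for }|x'-h|\le h/5,\\
t'dx'+t''\,d\big(\chi(x')(x''-h)\big)&\text{for }|x''-h|\le h/5.
\end{cases}
\label{eq:sheetform}
\end{equation}
Extend this to the strips around $x'=-h$ and $x''=-h$ by requiring invariance under $-1$.
The formulas agree at the crossings: they give $t'dx'+t''dx''$ near $(h,h)$, and $-t'dx'+t''dx''$ near $(h,-h)$.

Let $Q$ be the $x$-pillowcase with the four disks of radius $h/4$ around the cone points removed.
It deformation retracts to the image of the strips.
By Claim \ref{claim:extension}, $\alpha_t$ extends to a closed form on $Q$ which is a multiple of $\vartheta$ near each boundary circle.
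Fix such an extension.
Within distance $h/5$ of the three points
\[q_0=(h,h),\qquad q_1=(h,\tfrac12),\qquad q_2=(\tfrac12,h),\]
the graph of $\alpha_t$ is given by
\begin{equation}
y=(t',t''),\qquad y=(0,t''),\qquad y=(t',0)
\label{eq:constant}
\end{equation}
respectively.

\begin{lemma}[Sheets]
\label{lemma:sheets}
There is a coset $\Gamma^0$ of $\Gamma$ with the following property.
Fix a phase $t$, a subset $I\subset\{0,1,2\}$, and numbers $0<\delta<h/10$ and $\epsilon>0$.
Let $Q_I$ be $Q$ with the open $\delta$-disks around the points $q_\nu$, $\nu\in I$, removed.
Let $m_\nu$, $\nu\in I$, be sufficiently small numbers whose sum lies in $\Gamma^0$.
Then there is a closed form $\alpha$ on $Q_I$ such that
\begin{itemize}
\item $|\alpha-\alpha_t|<\epsilon$, and $\alpha=\alpha_t+m_\nu\vartheta$ near the boundary circle around $q_\nu$;
\item the graph of $\alpha$ together with one disk in each $x$-box is an embedded Lagrangian sphere with $|I|$ holes in $K$.
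\end{itemize}
\end{lemma}
\begin{proof}
Let $\Gamma_1,\dots,\Gamma_4$ be the cosets given by Proposition \ref{prop:box} for the four boxes, and put $\Gamma^0=-(\Gamma_1+\dots+\Gamma_4)$.
The periods $f_1,\dots,f_4$ of $\alpha_t$ around the cone points sum to zero.
Since $\Gamma$ is dense, we can choose $f'_l\in\Gamma_l$ as close to $f_l$ as we like for $l=1,2,3$.
Define $f'_4$ by $\sum f'_l+\sum m_\nu=0$.
Then $f_4'$ lies in $\Gamma_4$ and is close to $f_4$.

Claim \ref{claim:extension} gives a small closed form on $Q_I$ which equals $(f'_l-f_l)\vartheta$ and $m_\nu\vartheta$ near the respective boundary circles.
Add it to $\alpha_t$, and close up the graph with the disks $D_{f'_l}$.
\end{proof}

We call this surface a \emph{sheet of phase $t$, with flux $m_\nu$ at $q_\nu$}.

\section{Lagrangians in the Kummer Threefold}
\label{sec:main}
Let $U_i=\{|x_i-h|<h/4\}\subset E_i$.
This annulus is disjoint from $-U_i$, and $U_i\times E_j\times E_k$ misses the cuts along the fixed curves of $g_j$ and $g_k$.
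So $X$ contains the symplectic product
\[X_i=U_i\times K,\qquad(z',z'')=(z_j,z_k).\]
The group $G$ permutes the four sets $(\pm U_i)\times(\pm U_j)\times E_k$ freely and transitively.
Therefore
\[X_i\cap X_j=U_i\times U_j\times E_k,\]
and all six flat coordinates are well defined on this overlap.
A subset of $X_i$ has \emph{$i$-height $a$} if $x_i=h+a$ on it.
For a Lagrangian surface $\Sigma\subset K$ we write
\[[a]_i\times\Sigma=\{x_i=h+a\}\times\Sigma\subset X_i.\]
This is a Lagrangian of $i$-height $a$, diffeomorphic to $\TT\times\Sigma$.

\subsection{The Lagrangian of a Rod Link}
Let $R$ be a separated rod link as in Theorem \ref{thm:rods}.
A rod $r=\{y_j=t'_r,\ y_k=t''_r\}$ of type $i$ determines a phase $t_r=(t'_r,t''_r)\in(\frac18,\frac14)^2$.
Choose also an auxiliary phase $\hat t_r\in(\frac14,\frac38)^2$, and let $\hat r=\{y_k=\hat t'_r,\ y_i=\hat t''_r\}$ be the corresponding rod of type $j$.
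We require the coordinates of all these phases to be distinct.

Choose $0<\delta<h/10$ such that these coordinates are more than $10\delta$ from each other and from $\frac18,\frac14,\frac38$.
Let
\[B_i=\{|(y_j,y_k)-(0,\tfrac12)|\le\tfrac1{20}\}\subset\TT^3.\]
The solid tori $B_1,B_2,B_3$ and the closed $3\delta$-neighborhoods of all the rods $r$ and $\hat r$ are pairwise disjoint.

Finally take $\epsilon$ much smaller than $\delta$.
All heights and fluxes below are chosen less than $\epsilon$ in absolute value.
They are also chosen so small that Lemmas \ref{lemma:neck} and \ref{lemma:sheets} apply, and that the forms $\xi$ and $\sigma_r$ defined next have norm less than $\epsilon$.
Claim \ref{claim:parameters} shows that this is possible.

\paragraph{The central piece.}
Let $Y$ be the complement in $\TT^3$ of the open $\delta$-neighborhoods of the rods of $R$.
Given a class $\xi\in H^1(Y;\RR)$, put $a_r=\xi(\lambda_r)$ and $m_r=-\xi(\mu_r)$.
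By Claim \ref{claim:extension}, we can represent the class by a form $\xi$, depending linearly on it, such that:
\begin{itemize}
\item $\xi=a_r\,dy_i-m_r\vartheta$ within $3\delta$ of each rod $r\in R$ of type $i$, where $\vartheta$ is the angular form in $(y_j,y_k)$;
\item $\xi$ is a constant multiple of $dy_i$ on $B_i$, and within $3\delta$ of each rod $\hat r$ of type $i$.
\end{itemize}
We call the finitely many constants in the second item the \emph{excluded heights}.
The central piece is the graph $x=(h,h,h)+\xi(y)$ over $Y$.

\paragraph{The tubes.}
Let $r$ have type $i$.
Choose numbers $b_r,n_r,\hat n_r$, and put
\[b_r^-=b_r-n_r,\qquad a_r^+=a_r-\hat n_r.\]
From $\{\frac18\le y_k\le\frac38\}\subset\TT^3$ remove the open $\delta$-neighborhoods of the two rods
\[\{y_j=0,\ y_k=t''_r\}\quad\text{and}\quad\{y_k=\hat t'_r,\ y_i=0\}.\]
Call the regions $|y_k-t''_r|\le3\delta$ and $|y_k-\hat t'_r|\le3\delta$ the \emph{first} and \emph{second layers}.
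Define a closed form $\sigma_r$ as follows, in order of increasing $y_k$:
\[\sigma_r=\begin{cases}
a_r\,dy_i+b_r^-\,dy_j&\text{below the first layer},\\
a_r\,dy_i+\beta(y_j,y_k)&\text{in the first layer},\\
a_r\,dy_i+b_r\,dy_j&\text{between the layers},\\
\hat\beta(y_k,y_i)+b_r\,dy_j&\text{in the second layer},\\
a_r^+\,dy_i+b_r\,dy_j&\text{above the second layer}.
\end{cases}\]
Here $\beta$ and $\hat\beta$ are closed forms on pairs of pants.
They match the adjacent formulas near the ends of their layers, and they equal $-n_r\vartheta$ and $-\hat n_r\vartheta$ near the removed rods.
The definitions of $b_r^-$ and $a_r^+$ make the boundary periods sum to zero, so Claim \ref{claim:extension} provides such forms.
The \emph{tube} of $r$ is the graph
\[(x_i,x_j,x_k)=(h,h,\tfrac12)+\sigma_r(y).\]

\paragraph{The product pieces.}
To the rod $r$ of type $i$ we also associate the four Lagrangians of Table \ref{table:pieces}.
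By Lemmas \ref{lemma:caps} and \ref{lemma:sheets}, they exist provided that
\begin{equation}
a_r\in\Gamma^-,\qquad b_r\in\Gamma^+,\qquad m_r+n_r\in\Gamma^0,\qquad\hat n_r\in\Gamma^0.
\label{eq:cosets}
\end{equation}

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
Piece&Lagrangian&Surface in $K$\\ \hline
first sheet&$[a_r]_i\times\Sigma_r$&phase $t_r$, flux $m_r$ at $q_0$ and $n_r$ at $q_1$\\
second sheet&$[b_r]_j\times\hat\Sigma_r$&phase $\hat t_r$, flux $\hat n_r$ at $q_2$\\
bottom cap&$[b_r^-]_j\times C^-(a_r)$&disk bounded by a $y_i$-circle\\
top cap&$[a_r^+]_i\times C^+(b_r)$&disk bounded by a $y_j$-circle
\end{tabular}
\caption{The product pieces of a rod $r$ of type $i$. The coordinates $(z',z'')$ are $(z_j,z_k)$ in $X_i$ and $(z_k,z_i)$ in $X_j$.}
\label{table:pieces}
\end{table}

\begin{claim}
\label{claim:parameters}
The class $\xi$ and the numbers $b_r,n_r,\hat n_r$ can be chosen arbitrarily small, satisfying \eqref{eq:cosets} and the following two conditions.
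\begin{itemize}
\item Distinct rods of the same type have distinct $a_r$.
\item The numbers $b_r,b_r^-,a_r^+$, for all $r\in R$, are distinct from each other, from all the $a_r$, and from the excluded heights.
\end{itemize}
\end{claim}
\begin{proof}
Since $R$ is separated, some class $\xi_1\in H^1(Y;\ZZ)$ takes distinct values on the flat longitudes of rods of the same type.
Take
\[\xi=a\,[dy_1+dy_2+dy_3]+\gamma\,\xi_1\]
with $a\in\Gamma^-$ and $0\ne\gamma\in\Gamma$ both small.
Then every $a_r$ lies in $\Gamma^-$, and the first condition holds.
This fixes the $m_r$ and the excluded heights.
Now choose $b_r$, $n_r$ and $\hat n_r$ one after another.
By \eqref{eq:cosets} each ranges over a dense subset of $\RR$, and the second condition forbids finitely many values at each step.
\end{proof}

\paragraph{Gluing.}
Near $y_k=\frac18$, the tube and the bottom cap are both given by $(x_i,x_j,x_k)=(h+a_r,h+b_r^-,\frac12)$.
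They lie on opposite sides of this level, so they join smoothly.
The tube and the top cap join at $y_k=\frac38$ in the same way.

By \eqref{eq:constant}, the remaining boundary tori come in pairs which have exactly the form of the two ends of a neck.
For each rod $r$ we insert three necks, translated to the appropriate centers:
\begin{itemize}
\item $[a_r]_i\times Z_{m_r}$, from the central piece to the first sheet at $q_0$;
\item $[a_r]_i\times Z_{n_r}$, from the first layer of the tube to the first sheet at $q_1$;
\item $[b_r]_j\times Z_{\hat n_r}$, from the second layer of the tube to the second sheet at $q_2$.
\end{itemize}

\begin{definition}
The \emph{Lagrangian of the rod link $R$} is the closed immersed Lagrangian $L(R)\to X$ obtained from these pieces.
\end{definition}

As for the dimer Lagrangians of \cite{Hic}, the necks follow a bipartite graph.
Each one joins a graph over the $y$ variables to a graph over two of the $x$ variables.

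\subsection{Embeddedness and Topology}
\begin{prop}
\label{prop:embedded}
For sufficiently small $\epsilon$, the Lagrangian $L(R)$ is embedded.
\end{prop}
\begin{proof}
In this proof, count each neck as part of the central piece or tube to which it is attached.
These enlarged pieces are embedded, because the interior of each neck lies over the removed neighborhood of its rod.
The central piece lies in $\{|x-(h,h,h)|<2\delta\}$.
The tube of a rod of type $i$ lies in
\[O_i=\{|(x_i,x_j,x_k)-(h,h,\tfrac12)|<2\delta,\ \tfrac18\le y_k\le\tfrac38\}\subset X_i\cap X_j.\]

Two observations will be used repeatedly.
The first concerns a sheet attached by a neck at $q_\nu$.
The sheet has $|x-q_\nu|\ge\delta$ in $K$.
The interior of the neck, and the graph at its other end, have $|x-q_\nu|<\delta$.
So the sheet meets these only along the boundary of the neck.

The second concerns caps in the overlap $X_i\cap X_j$.
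Within $X_i$ the overlap is given by $|x'-h|<h/4$.
By Lemma \ref{lemma:caps}, a disk $C^-$ meets this region only in $\mathcal B$, and a disk $C^+$ has $|y''-\frac12|\le\frac18$ everywhere.
Within $X_j$ the overlap is given by $|x''-h|<h/4$, and the roles of $C^-$ and $C^+$ are exchanged.
Thus on $X_i\cap X_j$,
\begin{equation}
|y_k-\tfrac12|\le\tfrac18\ \text{ on caps in }X_i,\qquad|y_k|\le\tfrac18\ \text{ on caps in }X_j.
\label{eq:shadows}
\end{equation}

We now go through the pairs of distinct pieces.

\emph{Two product pieces in the same $X_i$.}
They have different $i$-heights by Claim \ref{claim:parameters}.

\emph{A product piece in $X_i$ and one in $X_j$.}
At a common point we have $|x_i-h|<\epsilon$ and $|x_j-h|<\epsilon$.
By \eqref{eq:sheetform}, a sheet of phase $t$ in $X_i$ then has $y_k=t''+O(\epsilon)$.
A sheet of phase $t$ in $X_j$ has $y_k=t'+O(\epsilon)$.
The coordinates of the phases are distinct points of $(\frac18,\frac38)$.
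Together with \eqref{eq:shadows}, this shows that the two pieces have different values of $y_k$.

\emph{The central piece and a product piece in $X_i$.}
Inside $\{|x-(h,h,h)|<2\delta\}$, a cap has $y\in B_i$ by Lemma \ref{lemma:caps}.
By \eqref{eq:constant}, a sheet has $y$ within $\epsilon$ of the rod $r$ or $\hat r$ given by its phase.
Over $B_i$ and near $\hat r$, the central piece has constant $i$-height, and this is an excluded height.
So it misses the caps and the second sheets.
Near $r$, the first observation shows that it meets the first sheet of $r$ only along their common boundary.

\emph{A tube and the central piece, or another tube.}
The three regions $O_i$ and the region containing the central piece are pairwise disjoint in $X$.
So we need only consider the tubes of two rods of the same type $i$.
Fix a level of $y_k$.
Outside its two layers, a tube has constant $i$-height and constant $j$-height on this level.
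Inside a layer, one of the two heights is still constant.
The layers of different tubes are disjoint.
So on each level there is a height which is constant on both tubes, and its two values differ by Claim \ref{claim:parameters}.

\emph{The tube of a rod $r$ of type $i$ and a product piece.}
The region $O_i$ misses $X_k$.
By \eqref{eq:constant}, a sheet of phase $t$ in $X_i$ meets $O_i$ only where $|y_k-t''|<\epsilon$.
A sheet in $X_j$ meets it only where $|y_k-t'|<\epsilon$.
For the two sheets of $r$, these levels lie in the corresponding layers, and the first observation applies.
For any other sheet they lie outside the layers.
There the tube has constant heights, which differ from the height of the sheet.

By \eqref{eq:shadows}, a cap in $X_j$ meets $O_i$ only at $y_k=\frac18$.
There the tube has $j$-height $b_r^-$.
The only cap in $X_j$ of this height is the bottom cap of $r$, which meets this level in its boundary.
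The same argument at $y_k=\frac38$ deals with caps in $X_i$.
\end{proof}

\begin{prop}
\label{prop:topology}
The Lagrangian $L(R)$ is diffeomorphic to $\TT^3_R$ and has vanishing Maslov class.
\end{prop}
\begin{proof}
The central piece is a copy of $Y$.
Let $r$ be a rod of type $i$.
We must show that the pieces belonging to $r$ form a solid torus in which $\lambda_r$ bounds a disk.
Write $\TT_i$ for the circle with coordinate $y_i$.

The second layer of the tube is $\TT_j$ times a pair of pants.
The second sheet and its neck form $\TT_j$ times a disk, which fills the hole of this pair of pants.
Their union is $\TT_j$ times an annulus bounded by $y_i$-circles.
The top cap is $\TT_i$ times a disk bounded by a $y_j$-circle.
So the part of the tube with $y_k\ge\frac14$, together with the pieces attached to it, is $\TT_i$ times a disk bounded by a $y_j$-circle.

The part of the tube with $y_k\le\frac14$ is $\TT_i$ times a pair of pants.
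The first sheet and its two necks form $\TT_i$ times an annulus.
Everything listed so far is therefore $\TT_i$ times an annulus.
One end is attached to $\partial Y$, where the factor $\TT_i$ is $\lambda_r$.
The other end is attached to the bottom cap, a solid torus in which $\TT_i$ bounds a disk.
This proves that $L(R)\cong\TT^3_R$.

The Maslov class in $H^1(L(R);\ZZ)$ is the class of the squared phase of the holomorphic volume form, a map $L(R)\to S^1$.
The central piece is the graph of a small form over a flat torus, in the region where the volume form is $dz_1\wedge dz_2\wedge dz_3$.
Scaling $\xi$ to zero deforms its phase to a constant.
So the Maslov class vanishes on $H_1(Y)$.
Since $L(R)$ is a Dehn filling of $Y$, the map $H_1(Y)\to H_1(L(R))$ is onto.
\end{proof}

\begin{remark}
The second sheet does not affect the topology.
Its flux moves the top cap to the height $a_r^+$, away from the height $a_r$ of the first sheet.
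The flux $n_r$ does the same for the bottom cap and the second sheet.
For this reason we never need to know how the disks of Proposition \ref{prop:box} intersect one another in $K$.
\end{remark}

\begin{theorem}
\label{thm:main}
Every closed connected orientable three-manifold is diffeomorphic to an embedded Lagrangian submanifold of $(X,\omega)$ with vanishing Maslov class.
\end{theorem}
\begin{proof}
The form $\omega$ was fixed in Section \ref{subsec:pieces}, independently of any link.
By Theorem \ref{thm:rods}, the given manifold is $\TT^3_R$ for a separated rod link $R$.
Apply Propositions \ref{prop:embedded} and \ref{prop:topology} to $L(R)$.
\end{proof}

\subsection{Polarizations and Further Questions}
\begin{corollary}
\label{cor:integral}
Every closed connected orientable three-manifold embeds in $X$ as a Maslov zero Lagrangian for some Ricci-flat K\"ahler form with integral class.
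\end{corollary}
\begin{proof}
Let $L\subset(X,\omega)$ be given by Theorem \ref{thm:main}.
The kernel of $H^2(X;\RR)\to H^2(L;\RR)$ is defined over $\QQ$ and contains $[\omega]$.
It has a basis represented by closed forms which vanish near $L$.
So there is an arbitrarily small combination $\beta$ of these forms for which $[\omega+\beta]$ is rational.
The submanifold $L$ is Lagrangian for $\omega+\beta$.

Since $h^{2,0}(X)=0$, the harmonic representative $\beta'$ of $[\beta]$ is a small form of type $(1,1)$.
So $\omega+\beta'$ is K\"ahler, and the segment from $\omega+\beta$ to $\omega+\beta'$ consists of symplectic forms.
By Yau's theorem, a segment of cohomologous K\"ahler forms joins $\omega+\beta'$ to a Ricci-flat one.
Moser's theorem carries $L$ along both segments, and its Maslov class stays zero by continuity.
Rescaling makes the class integral.
\end{proof}

The construction needs the density of $\Gamma$ to treat links with arbitrarily many rods.
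It therefore leaves open the case of a single polarization.

\begin{question}
Is there a Calabi-Yau threefold with a fixed integral K\"ahler class, such as the quintic, which contains every closed orientable three-manifold as a Lagrangian?
\end{question}

The question of \cite{MW} about real loci also remains.
A component of the real locus of a real Calabi-Yau threefold is an embedded special Lagrangian.
Theorem \ref{thm:main} shows that being an embedded Maslov zero Lagrangian in such a threefold cannot, on its own, rule out any orientable three-manifold.

\begin{question}
Can a closed hyperbolic three-manifold be a component of the real locus of a real Calabi-Yau threefold?
\end{question}

\end{document}
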